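\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Near-critical Eulerian percolation]{How does Eulerian percolation on $\Z^2$ begin to percolate?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The threshold $p_c$ of Eulerian percolation on $\Z^2$ is given by the critical point of the Ising model. We prove that the supercritical phase is nevertheless not governed by the Ising correlation length. The connectivity length has exponent $1$ below $p_c$ and at least $13/8$ above, and the density of the infinite cluster vanishes polynomially faster than Ising scaling suggests. The same mechanism determines the critical field for the percolation of plus spins in the Ising model: $h_c(\beta)=(\beta_c-\beta)^{5/2+o(1)}$. We also show that Eulerian percolation on $\Z^2$ is not stochastically increasing in $p$.
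\end{abstract}

\maketitle

\section{Introduction}

Open each edge of a graph independently with probability $p$, and condition on all degrees being even. The result is Eulerian percolation, also called the loop $O(1)$ model. Garet, Marchand and Marcovici \cite{GMM} showed that on $\Z^2$ it has a unique Gibbs measure $\mu_p$, which is the law of the contours of the Ising model on the dual lattice at inverse temperature $\beta=\frac12\log\frac{1-p}{p}$. They also located its threshold at $p_c=1-1/\sqrt2$, the value corresponding to $\beta_c=\frac12\log(1+\sqrt2)$: all clusters are finite for $p\le p_c$, and there is an infinite one for $p>p_c$, $p\neq1-p_c$. Later work has mostly concerned higher dimensions \cite{HKK,HK}. Here we stay in the plane and ask how the infinite cluster appears. There are three results.

\medskip
1. Let $\mathcal C_0$ be the open cluster of the origin. Define the density of the infinite cluster and the connectivity length by
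\[
\theta(p)=\mu_p(|\mathcal C_0|=\infty),\qquad
\frac1{L(p)}=-\limsup_{n\to\infty}\frac1n\log\mu_p(n\le\diam\mathcal C_0<\infty).
\]
The Ising correlation length is of order $|p-p_c|^{-1}$, and critical contours have dimension $11/8$. The usual scaling picture would therefore give $L(p)\approx|p-p_c|^{-1}$ on both sides of $p_c$, and $\theta(p)\approx(p-p_c)^{5/8}$. On the supercritical side both statements are false.

\begin{theorem}\label{th:euler}
There are constants $c,C>0$ such that the following holds for every $\eps>0$ and every $p$ close enough to $p_c$, depending on $\eps$.
\begin{itemize}
\item If $p<p_c$, then $c(p_c-p)^{-1}\le L(p)\le C(p_c-p)^{-1}$.
\item If $p>p_c$, then
\begin{gather*}
(p-p_c)^{-13/8+\eps}\le L(p)\le(p-p_c)^{-C},\\
(p-p_c)^{C}\le\theta(p)\le(p-p_c)^{5/8+c}.
\end{gather*}
\end{itemize}
Moreover, the probability that the infinite cluster meets a given box of side $(p-p_c)^{-13/8+\eps}$ tends to $0$ as $p\downarrow p_c$.
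\end{theorem}

2. What stops an Eulerian cluster is a nearest-neighbour circuit of equal spins, so the problem is dual to the percolation of Ising spins. Consider the Ising model on $\Z^2$ with weights $\exp(\beta\sum\sigma_x\sigma_y+h\sum\sigma_x)$ and $\beta<\beta_c$. Let $h_c(\beta)$ be the infimum of the fields for which the plus spins percolate. Higuchi \cite{Hi1,Hi2} proved that $h_c(\beta)>0$ and that the transition at $h_c(\beta)$ is sharp. Scaling relations at fixed $\beta$ were obtained in \cite{HTZ}. We find the exponent with which this transition line reaches the critical point.

\begin{theorem}\label{th:field}
As $\beta\uparrow\beta_c$,
\[
h_c(\beta)=(\beta_c-\beta)^{5/2+o(1)},
\]
and the density of plus spins at $(\beta,h_c(\beta))$ is $\frac12+(\beta_c-\beta)^{3/4+o(1)}$.
\end{theorem}

Thus $h_c$ is much smaller than the natural scale $(\beta_c-\beta)^{15/8}$ of the field. Using field theory, Delfino \cite{De} and Delfino and Viti \cite{DV} argued that the departure of this line from $h=0$ is entirely a correction to scaling. Theorem~\ref{th:field} confirms their picture. We know of no earlier derivation of the exponent.

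Here is the mechanism. Write $\xi=(\beta_c-\beta)^{-1}$, and put an additional independent spin in each face of the square lattice. If these spins are fair, the model is self-dual at zero field. If they are all minus, we recover nearest-neighbour percolation of plus spins. A face matters at scale $\xi$ only if four long interfaces leave it, that is, only if it is a branching vertex of a large Eulerian cluster. The four-arm exponent of the critical Ising model is $21/8$, so a box of side $\xi$ contains about $\xi^{-5/8}$ such faces on average; this negative dimension is familiar in physics \cite{BKN}. A field $h$ has an effect of order $h\xi^{15/8}$ in the same box, and the two effects balance at $h=\xi^{-5/2}$. Our main estimate, Proposition~\ref{prop:main}, says that this rate of exchange is valid for crossings at all polynomial scales above $\xi$, although we do not know the size of either effect at those scales.

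The table lists the exponents of $|p-p_c|$.
\[
\begin{array}{|l|c|c|c|c|}
\hline
 & 1/L,\ p<p_c & 1/L,\ p>p_c & \theta & h_c\\ \hline
\text{Ising scaling} & 1 & 1 & 5/8 & 15/8\\ \hline
\text{proved here} & 1 & \ge 13/8 & >5/8 & 5/2\\ \hline
\end{array}
\]
We do not determine the two middle exponents. If the self-dual model has, above scale $\xi$, the four-arm and two-arm exponents $5/4$ and $1/4$ of Bernoulli percolation, one expects $\xi^{-5/8}(L/\xi)^{3/4}\approx1$ and $\theta\approx\xi^{-5/8}(L/\xi)^{-1/4}$. This heuristic leads to:

\begin{conj}
As $p\downarrow p_c$, $L(p)=(p-p_c)^{-11/6+o(1)}$ and $\theta(p)=(p-p_c)^{5/6+o(1)}$.
\end{conj}

3. It was conjectured in \cite{GMM} that $\mu_p$ is stochastically increasing in $p$ on every Eulerian graph. Klausen \cite{Kl} disproved this with specially built finite graphs. We show that it fails on the square lattice itself.

\begin{theorem}\label{th:mono}
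There is a finite set $F$ of edges of $\Z^2$ such that the map $p\mapsto\mu_p(\text{all edges of $F$ are open})$ is strictly decreasing in a neighbourhood of $p_c$.
\end{theorem}

Section~\ref{sec:model} introduces the model with face spins and its mixing properties. Section~\ref{sec:arms} studies interfaces below scale $\xi$. Section~\ref{sec:main} compares two derivatives of a crossing probability, in the manner of Aizenman and Grimmett \cite{AG}, but with matching bounds in the two directions. Theorems~\ref{th:euler} and~\ref{th:field} follow in Section~\ref{sec:perco}. Theorem~\ref{th:mono} is proved independently in Section~\ref{sec:mono}.

\section{The Ising model with face spins}\label{sec:model}

In Sections~\ref{sec:model}--\ref{sec:perco} the Ising spins sit on $\Z^2$ and the Eulerian configuration on the dual lattice. Distances are in the supremum norm. We put $\Lambda_n=[-n,n]^2$ and $\Lambda_n(x)=x+\Lambda_n$, and write $\Lambda_{m,n}$ for the closed annulus between $\partial\Lambda_m$ and $\partial\Lambda_n$. Integer parts are omitted. The letters $c,C$ denote positive absolute constants, unless a dependence is indicated. Except when stated otherwise, $\beta<\beta_c$ and $\xi=(\beta_c-\beta)^{-1}$ is large. A quantity is \emph{negligible} if it is $O(\xi^{-M})$ for every $M$.

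\subsection*{The triangulation and its interfaces}
Let $\T$ be the triangulation obtained from $\Z^2$ by adding each face centre $f_x=x+(\frac12,\frac12)$ and joining it to the four corners of its face. Given $h=(h_x)$ and $s=(s_x)$, let $\P_{h,s}$ be the following law on colourings of $\T$ by $\pm$. The spins on $\Z^2$ form an Ising model with inverse temperature $\beta$ and field $h$. Independently of everything else, $f_x$ is $+$ with probability $s_x\in[0,1]$. We write $\P_c$ for the law at $\beta=\beta_c$ and $h=0$, with the same $s$. All estimates are uniform in $s$. The field is \emph{admissible} if
\[
0\le h_x\le\xi^{-9/4}\quad\text{for all }x.
\]

Paths are paths of $\T$. A path is \emph{strong} if it uses no face centre. When $s\equiv0$, all plus paths are strong.

Extend a colouring to the plane, affinely on each triangle. Its zero set is a union of disjoint simple curves, the \emph{interfaces}, which cross the bichromatic edges at their midpoints. The vertices along one side of an interface form a monochromatic path. A \emph{crossing arc} of $\Lambda_{m,n}$ is a component of the zero set in this annulus that joins its two boundaries. The number of crossing arcs is even.

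\subsection*{Known results}
We use freely the FKG, Griffiths and GHS inequalities and the Edwards--Sokal coupling with the FK model. We also need the following facts, all at zero field. A few others are quoted where they are used.

\smallskip
(K1) \cite{DHN} For the critical FK-Ising model in a rectangle of bounded aspect ratio, the probability of an open crossing lies in $[c,1-c]$, whatever the boundary condition. By monotonicity the upper bound holds for all $\beta\le\beta_c$. At $\beta_c$, the origin is connected to $\partial\Lambda_n$ with probability at least $cn^{-1/8}$.

(K2) \cite{MW} We have $\langle\sigma_0\sigma_x\rangle_{\beta_c}\asymp|x|^{-1/4}$ and $\langle\sigma_0\sigma_x\rangle_\beta\le e^{-c|x|/\xi}$. Hence $\chi:=\sum_x\langle\sigma_0\sigma_x\rangle_\beta\le\xi^{7/4+o(1)}$. The nearest-neighbour correlation $u$ satisfies $|u(\beta_c+\lambda)-u(\beta_c)|\le C|\lambda|\log(1/|\lambda|)$ for small $|\lambda|$.

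(K3) (\cite{Wu}, and \cite[Theorem 1.1]{KSL} in this form.) Let $\alpha_2=5/8$ and $\alpha_4=21/8$. For $j\in\{2,4\}$ and $m\ge4$, the $\P_c$-probability that $\Lambda_{m,n}$ is crossed by $j$ disjoint strong paths of alternating colours is $(m/n)^{\alpha_j+o(1)}$ as $n/m\to\infty$.

(K4) \cite[Section 3]{BH} An Ising loop is a closed dual path that repeats no edge and has $+$ on its left and $-$ on its right. It is leftmost if it follows a strong plus path. At $\beta_c$, in a square with plus boundary condition, the leftmost loops converge to nested $\mathrm{CLE}_3$ as the mesh tends to $0$. For every $\delta>0$, with probability tending to $1$, every Ising loop of diameter larger than $\delta$ is within $\delta$ of a leftmost loop, in the uniform distance up to reparametrization. The loops of $\mathrm{CLE}_3$ are simple, and finitely many have diameter larger than $\delta$.

\subsection*{Mixing above and below the correlation length}

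\begin{lemma}\label{lem:mix}
Let $h$ be any field and $S$ a finite set. As the spins at distance more than $d$ from $S$ vary, the conditional law of the spins in $S$ varies by at most $C|S|de^{-cd/\xi}$ in total variation.
\end{lemma}

In particular the Gibbs measure is unique, and the same bound applies to a change of the field at distance more than $d$ from $S$.

\begin{proof}
By monotone coupling, it is enough to bound the difference between the expectations of $\sigma_x$ under plus and minus boundary conditions outside $\Lambda_d(x)$. Ding, Song and Sun \cite[Theorem 1.1]{DSS} proved that, among all fields, this difference is largest for $h=0$. In that case the GHS inequality bounds it by $C\sum_{y\in\partial\Lambda_d}\langle\sigma_0\sigma_y\rangle_\beta$, and (K2) applies.
\end{proof}

\begin{lemma}\label{lem:ratio}
Let $\beta\le\beta_c$ and $h=0$. The laws of the spins in $\Lambda_n$ under any two boundary conditions outside $\Lambda_{2n}$ have a ratio bounded by $C$. If $n\le\xi^{9/8}$, this remains true when an admissible field is added to either law.
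\end{lemma}

\begin{proof}
The field changes each weight by a factor at most $\exp(Cn^2\xi^{-9/4})$, so the second statement follows from the first. Let $Z(\zeta,\eta)$ be the partition function of $\Lambda_{2n}\setminus\Lambda_n$ with spins $\zeta$ inside and $\eta$ outside. The FKG lattice condition is preserved by summing over spins, so $\log Z$ is supermodular. Thus $\zeta\mapsto Z(\zeta,+)/Z(\zeta,\eta)$ is increasing, and the ratio of its extreme values is
\[
\frac{Z(+,+)Z(-,\eta)}{Z(-,+)Z(+,\eta)}\le\frac{Z(+,+)Z(-,-)}{Z(-,+)Z(+,-)}=\Big(\frac{Z(+,+)}{Z(+,-)}\Big)^2 .
\]
Now $Z(+,-)/Z(+,+)$ is the probability that no open path crosses the annulus in the wired FK model. It is at least $c$ by (K1) and FKG.
\end{proof}

\begin{lemma}\label{lem:transfer}
Fix $\eps>0$. If $h$ is admissible, $n\le\xi^{1-\eps}$, and $E$ depends only on $\Lambda_n$, then up to negligible additive errors
\[
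c\,\P_c(E)\le\P_{h,s}(E)\le C\,\P_c(E).
\]
The event $E$ may also depend on the FK edges in $\Lambda_n$.
\end{lemma}

\begin{proof}
Let $H$ be the sum of $\sigma_x\sigma_y-u(\beta_c)$ over the edges of $\Z^2$ with an endpoint in $\Lambda_{2n}$. Set $\psi(\lambda)=\log\E_ce^{\lambda H}$ and $\nu_\lambda=e^{\lambda H-\psi(\lambda)}\P_c$. Under $\nu_\lambda$ these edges have coupling $\beta_c+\lambda$. By Griffiths' inequality, their correlations lie between $u(\beta_c)$ and $u(\beta_c+\lambda)$. So $|\psi'(\lambda)|\le Cn^2|\lambda|\log(1/|\lambda|)$ by (K2), and $0\le\psi(\lambda)\le1$ for $|\lambda|\le\xi^{-1+\eps/2}$.

The event $\{|H|>\xi\}$ is therefore negligible under $\P_c$, by Markov's inequality, and under $\nu_{-1/\xi}$, by Cauchy--Schwarz. Outside it, the density of $\nu_{-1/\xi}$ lies in $[e^{-2},e]$. Lemma~\ref{lem:ratio} compares $\nu_{-1/\xi}$ with $\P_{h,s}$ on $\Lambda_n$.

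An FK edge $e$ is open when its two spins agree and $U_e=1$, where the marks $U_e$ are independent Bernoulli variables of parameter $1-e^{-2\beta}$. Passing from $\beta_c$ to $\beta$ tilts their law by $\exp(\lambda\sum U_e)$ with $\lambda=O(1/\xi)$, and the same argument applies to them.
\end{proof}

Together with (K1), these two lemmas give, for admissible $h$, $n\le\xi^{1-\eps}$ and either colour $\tau$,
\begin{equation}\label{eq:circuit}
\P_{h,s}\big(\text{a strong $\tau$ circuit in $\Lambda_{2n}\setminus\Lambda_n$ surrounds $\Lambda_n$}\ \big|\ \sigma_{\Lambda_{4n}^c}\big)\ge c .
\end{equation}

\subsection*{Passing through the correlation length}
Lemma~\ref{lem:mix} is useful slightly above $\xi$, and Lemma~\ref{lem:transfer} slightly below. To link the two ranges we adapt the recursion used by Lubetzky and Sly \cite{LS} for the critical Glauber dynamics. For an event $A$ and a set $B$, put
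\[
V(B)=\E_{h,s}\big[\Var(\1_A\mid\sigma_{B^c})\big].
\]
This quantity is increasing in $B$.

\begin{lemma}\label{lem:poincare}
If $h$ is admissible and $C\le r\le\ell\le\xi^{9/8}$, then
\[
V(\Lambda_\ell(x))\le(2\ell/r)^C\,r^{-2}\sum_{y\in\Lambda_{2\ell}(x)\cap\Z^2}V(\Lambda_r(y)).
\]
\end{lemma}

\begin{proof}
Let $B\subset\Lambda_\ell(x)$ be a rectangle with aspect ratio at most $2$ and sides at least $r/8$. Cut its longer side, say the horizontal one, into thirds. Let $B_1$ be the left two thirds of $B$ and $B_2$ the right two thirds. We claim that
\begin{equation}\label{eq:twoblock}
V(B)\le C\big(V(B_1)+V(B_2)\big).
\end{equation}
Iterating this $O(\log(2\ell/r))$ times gives a rectangle $b\subset\Lambda_\ell(x)$, with sides at most $r/2$, such that $V(\Lambda_\ell(x))\le(2\ell/r)^CV(b)$. Since $b\subset\Lambda_r(y)$ for at least $r^2$ sites $y\in\Lambda_{2\ell}(x)$, the lemma follows.

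To prove \eqref{eq:twoblock}, fix the spins outside $B$. The field changes conditional laws in $B$, and hence conditional variances, by bounded factors. So we may take $h=0$.

Consider two configurations on the right third. For each, the FK configuration in $B_1$ has the wired law conditioned on a decreasing event: no open path joins boundary spins of opposite signs. Revealing one edge at a time, we can therefore couple both below a wired configuration $\bar\omega$ while exploring the vertices that $\bar\omega$ joins, inside $B_1$, to the right side of $B_1$. When the exploration ends, the edges separating the remaining vertices from the explored ones and from the right side are closed in all three configurations. The remaining spins then have the same conditional law in both systems. By (K1), the exploration misses the left third with probability at least $c$. So the two laws of the left third are at total variation distance at most $1-c$.

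Let $P_i$ be the conditional expectation given the spins outside $B_i$. We have shown that $P_1P_2P_1$ contracts oscillations by the factor $1-c$. This operator is self-adjoint and nonnegative, so its norm on centred functions in $L^2$ is at most $1-c$. For centred $g$ we get
\[
\|g\|\le\|g-P_2P_1g\|+\|P_2P_1g\|\le\|g-P_2g\|+\|g-P_1g\|+\sqrt{1-c}\,\|g\| .
\]
Apply this to $\1_A$ minus its mean, and average over the spins outside $B$.
\end{proof}

\section{Interfaces below the correlation length}\label{sec:arms}

Let $I_j(m,n)$ be the event that, for some colouring of the faces, $\Lambda_{m,n}$ has at least $j$ crossing arcs. It depends only on the Ising spins. Say that a face \emph{branches up to distance $n$} if its corners alternate in colour and each of the four interfaces leaving its sides gets to distance $n$ from its lower left corner before returning to the face. This does not depend on the colour of its centre. Let $Q(n)$ be this event for the face of $f_0$.

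\begin{lemma}\label{lem:arms}
For $\eps>0$, $j\in\{2,4\}$ and $2\le m\le n$,
\[
\P_c(I_j(m,n))\le C(\eps)(m/n)^{\alpha_j-\eps},\qquad \P_c(Q(n))\ge c(\eps)n^{-21/8-\eps}.
\]
\end{lemma}

\begin{proof}
For the lower bound, take four alternating strong arms across $\Lambda_{4,n}$, and cut them at their last visits to a fixed large $\ell^1$-ball. Any four boundary vertices of that ball can be joined inside it to the corners of the face of $f_0$ by disjoint strong paths. Recolouring the ball costs a constant and extends the arms to these corners. Each interface is then confined between two arms, so $Q(n)$ holds. Now use (K3).

For the upper bound, fix a large $K$ and call \emph{middle faces} those of $\Lambda_{2m,Km/2}$. Let $N_m$ be the event that, for some colouring of the faces, a middle face branches up to distance $m/2$. We claim that $\P_c(N_m)\to0$ as $m\to\infty$. By Lemma~\ref{lem:ratio} we may impose plus spins outside $\Lambda_{2Km}$, so that all interfaces are loops. The four interfaces leaving a branching face then form two long arcs. For one of the two colours of its centre, these arcs belong to a single loop. The corresponding Ising loop has a double point that splits it into two loops of diameter at least $m/3$. A uniform limit of such loops, rescaled by $m$, is not simple. So (K4) proves the claim.

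Outside $N_m$, recolouring a middle face does not change how the interfaces in $\Lambda_{m,Km}$ pair up their endpoints on the boundary. This is clear if the corners of the face do not alternate. If they do, two adjacent sides of the face are joined by a short arc, and the interfaces through the other two sides are joined to each other for either colour of the centre.

Suppose that $I_j(m,Km)\setminus N_m$ occurs. Fix a colouring with at least $j$ crossing arcs, and $j$ consecutive sectors between these arcs. We identify each sector by its arc on $\partial\Lambda_m$, which does not depend on the middle faces. Colouring all middle faces minus, we find in each plus sector a plus crossing that uses no middle face centre. Colouring them plus, we find such a minus crossing in each minus sector. Stop these $j$ paths at their first visit to $\partial\Lambda_{Km/2}$, and then start them at their last visit to $\partial\Lambda_{2m}$. They become strong arms of alternating colours.

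By (K3), $\P_c(I_j(m,Km))\le K^{-\alpha_j+\eps/2}$ when $K$ is large and $m\ge m_0(K)$. By Lemma~\ref{lem:ratio}, the same probability conditioned on the spins outside $\Lambda_{2Km}$ is at most $(3K)^{-\alpha_j+\eps}$, if $K$ is large enough. It remains to multiply these bounds along a geometric sequence of scales of ratio $3K$.
\end{proof}

We next need a form of Kesten's separation of arms \cite{Ke}. Since a loss of $\xi^\eps$ is harmless, it is enough to find one good scale among many. For $2n\le k\le3n$, let $\Sep_\eta(n,k)$ be the event that the crossing arcs of $\Lambda_{k,4n}$ meet $\partial\Lambda_k$ at mutual distances at least $\eta n$, and that the same holds for the crossing arcs of $\Lambda_{n,k}$.

\begin{lemma}\label{lem:sep}
For $\eps\in(0,\frac1{10})$ and $M>0$ there is $\eta>0$ such that the following holds for large $\xi$. For every admissible $h$, every $a\in[\xi^{1/2},\xi^{1-2\eps}]$ and every event $E$, there are integers $n\in[a,a\xi^\eps]$ and $k\in[2n,3n]$ with
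\[
\P_{h,s}\big(E\cap\Sep_\eta(n,k)\big)\ge\frac{\P_{h,s}(E)-\xi^{-M}}{\log\xi}.
\]
\end{lemma}

\begin{proof}
For small $\lambda$, let $D_n(\lambda)$ be the event that there is no $z\in\Lambda_{2n,3n}$ with three disjoint arcs of interface going from distance $\lambda n$ to distance $\lambda^{1/10}n$ of $z$. Cover the annulus by $C\lambda^{-2}$ boxes of side $\lambda n$. Three crossing arcs imply four, so Lemma~\ref{lem:arms} gives, for $n\ge1/\lambda$,
\[
\P_c(D_n(\lambda)^c)\le C\lambda^{-2}(\lambda^{9/10})^{5/2}=C\lambda^{1/4}.
\]
Let $\eta<\lambda$ and $G_n=D_n(\lambda)\cap D_n(\eta)$. We show that, if $\eta$ is small enough in terms of $\lambda$ and $n$ is large, then on $G_n$ the event $\Sep_\eta(n,k)$ holds for at least half of the integers $k\in[2n,3n]$.

On $D_n(\lambda)$, at most $C\lambda^{-2}$ components of the zero set in $\Lambda_{n,4n}$ meet both its boundary and $\Lambda_{2n,3n}$. Call them \emph{long}. Suppose that two crossing arcs $\gamma,\gamma'$ of $\Lambda_{k,4n}$ end on $\partial\Lambda_k$ within $\eta n$ of each other. Follow the interface beyond the endpoint of $\gamma$. On $D_n(\eta)$, it must run into $\gamma'$ before getting to distance $\eta^{1/10}n$. So $\gamma$, $\gamma'$ and this link form a long component, on which the minimum of the norm lies in $[k-\eta^{1/10}n,k]$. For arcs of $\Lambda_{n,k}$, the maximum lies in $[k,k+\eta^{1/10}n]$ in the same way. Hence at most $C\lambda^{-2}(\eta^{1/10}n+1)\le n/2$ values of $k$ fail.

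Now let $n$ range over the powers of $10$ in $[a,a\xi^\eps]$. The event $G_n$ depends only on $\Lambda_{n,4n}$. By Lemma~\ref{lem:ratio}, the $\P_c$-probability that no $G_n$ occurs is at most $(C\lambda^{1/4})^{c\eps\log\xi}$. For $\lambda$ small, Lemma~\ref{lem:transfer} bounds its $\P_{h,s}$-probability by $\xi^{-M}$. Averaging over $n$ and then over $k$ concludes the proof.
\end{proof}

\section{Pivotal faces and the magnetic field}\label{sec:main}

Let $R$ be a rectangle with integer corners, and let $A$ be the event that a plus path in $R$ joins two given opposite sides. Its complement is the event that a minus path joins the other two. For a set $B$, let $A^{B,\pm}$ be the event that $A$ holds once $B$ is recoloured $\pm$. Put $\Piv(B)=A^{B,+}\setminus A^{B,-}$. Writing $\P=\P_{h,s}$, set
\[
\pi(x)=\frac{\partial\P(A)}{\partial s_x}=\P(\Piv(\{f_x\})),\qquad
\kappa(x)=\frac{\partial\P(A)}{\partial h_x}=\Cov(\sigma_x,\1_A)\ge0 .
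\]
All sums below are over sites of $\Z^2$.

\begin{prop}\label{prop:main}
Let $\eps,M>0$, and let $\xi$ be large enough in terms of $\eps$ and $M$. Suppose that $h$ is admissible, that $R$ has sides at most $\xi^M$, and that $S\subset R$ is at distance at least $\xi^{9/8}$ from $\partial R$. Then
\begin{align}
\sum_{x\in S}\pi(x)&\le\xi^{-5/2+\eps}\sum_{x\in R}\kappa(x)+\xi^{-1},\label{eq:main1}\\
\sum_{x\in S}\kappa(x)&\le\xi^{5/2+\eps}\sum_{x\in R}\pi(x)+\xi^{-1}.\label{eq:main2}
\end{align}
\end{prop}

For the proof, take $\eps$ small and put
\[
r=\xi^{1-3\eps},\qquad\ell=\xi^{1+\eps},\qquad\Pi(x)=\P\big(\Piv(\Lambda_r(x))\big).
\]
We write $X\lesssim Y$ if, for every $M'$, we have $X\le\xi^{C\eps}Y+\xi^{-M'}$ as soon as $\xi\ge\xi_0(\eps,M')$. Here $C$ is absolute. In the next two lemmas $h$ is admissible and $\Lambda_\ell(x)\subset R$.

\subsection{The effect of the field}

\begin{lemma}\label{lem:field}
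We have
\begin{gather}
V(\Lambda_r(x))\le\Pi(x)\lesssim V(\Lambda_\ell(x)),\label{eq:a}\\
\sum_{y\in\Lambda_{\ell/2}(x)}\kappa(y)\lesssim\xi^{15/8}\,V(\Lambda_\ell(x)),\label{eq:b}\\
V(\Lambda_r(x))\lesssim\xi^{1/8}\kappa(x).\label{eq:c}
\end{gather}
\end{lemma}

\begin{proof}
Take $x=0$ and write $A^\pm=A^{\Lambda_r,\pm}$. The function $g=\P(A\mid\sigma_{\Lambda_r^c})$ equals $1$ on $A^-$, so $g(1-g)\le g-\1_{A^-}$. Therefore
\begin{equation}\label{eq:V}
V(\Lambda_r)\le\P(A)-\P(A^-)\le\Pi(0).
\end{equation}

Under any law, $|\Cov(Y,\1_A)|\le2\|Y\|_\infty\Var(\1_A)$. Let $Y$ depend only on $\Lambda_{\ell/2}$, and apply this conditionally on the spins outside $\Lambda_\ell$. By Lemma~\ref{lem:mix}, the conditional expectation of $Y$ is almost constant. So there is a negligible $\delta$ with
\begin{equation}\label{eq:cov}
|\Cov(Y,\1_A)|\le2\|Y\|_\infty\big(V(\Lambda_\ell)+\delta\big).
\end{equation}

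1. Let $O^\pm$ be the event that a strong $\pm$ circuit in $\Lambda_{2r}\setminus\Lambda_r$ surrounds $\Lambda_r$. On $O^\pm$, the events $A$ and $A^\pm$ coincide. By FKG,
\begin{align*}
\Cov(\1_{O^+},\1_A)&\ge\P(O^+)\big(\P(A^+)-\P(A)\big),\\
-\Cov(\1_{O^-},\1_A)&\ge\P(O^-)\big(\P(A)-\P(A^-)\big).
\end{align*}
Adding these and using \eqref{eq:circuit} and \eqref{eq:cov}, we obtain \eqref{eq:a}.

2. Let $\Sigma$ be the sum of the Ising spins in $\Lambda_{\ell/2}$. At zero field, $\E\Sigma^2\le C\ell^{15/4}$ by (K2), and $\E e^{t\Sigma}\le\exp(t^2\E\Sigma^2/2)$ by Newman's inequality \cite{Ne}. So the event $\{|\Sigma|>\xi^\eps\ell^{15/8}\}$ is negligible. It remains so in the field $h$, by Lemma~\ref{lem:ratio}. Applying \eqref{eq:cov} to $\Sigma$ truncated at this level gives \eqref{eq:b}.

3. Use the Edwards--Sokal coupling in a large box with plus boundary condition. The boundary and the field are represented by a ghost vertex $\mathfrak g$ of spin $+$. An edge is open when its spins agree and its independent mark $U_e$ equals $1$. Let $J$ be the event that $0$ is joined, by open lattice edges of $\Lambda_{2r}$, to an open circuit in $\Lambda_{2r}\setminus\Lambda_r$ surrounding $\Lambda_r$. Put $J^-=J\cap\{\sigma_0=-1\}$ and $J'=J\cup\{0\leftrightarrow\mathfrak g\}$. Then
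\[
\sigma_0=\sigma_0\1_{(J')^c}+\1_{J'\cap\{\sigma_0=+1\}}-\1_{J^-}.
\]
Given the edges, and outside $J'$, the cluster of $0$ has a fair sign independent of the other spins. So the first term is centred and has nonnegative covariance with $\1_A$. For fixed marks, the second term is increasing in the spins, so its covariance with $\1_A$ is also nonnegative. For fixed marks, $J^-$ is decreasing in the spins, and $A=A^-$ on $J^-$. By FKG,
\[
\kappa(0)\ge-\Cov(\1_{J^-},\1_A)\ge\P(J^-)\big(\P(A)-\P(A^-)\big).
\]
This inequality involves only local events, so it passes to infinite volume. By (K1), FKG and Lemma~\ref{lem:transfer}, $\P(J^-)\ge cr^{-1/8}$. With \eqref{eq:V}, this proves \eqref{eq:c}.
\end{proof}

\subsection{The effect of a face}

\begin{lemma}\label{lem:face}
We have $\pi(x)\lesssim\xi^{-21/8}\,\Pi(x)$ and $\Pi(x)\lesssim\xi^{21/8}\,\pi(x)$.
\end{lemma}

\begin{proof}
Take $x=0$. Add to $R$ one \emph{terminal} vertex for each side, joined to all vertices of that side and to the two neighbouring terminals. Colour plus the terminals of the two sides that define $A$, and minus the other two. Four interfaces start from the edges between terminals, and the endpoint of any one of them determines whether $A$ holds. So on $\Piv(B)$, each of them enters a triangle with a vertex in $B$.

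It follows that $\Piv(\{f_0\})\subset I_4(2,r/2)\cap\Piv(\Lambda_r)$. The last event depends only on the spins outside $\Lambda_r$. Lemmas~\ref{lem:ratio}, \ref{lem:transfer} and~\ref{lem:arms} give the first inequality. We prove the second in three steps.

\smallskip
1. \emph{Separation.} Fix $M'$ and let $\eta$ be given by Lemma~\ref{lem:sep}. Apply that lemma to $\Piv(\Lambda_r)$ with $a=10r$. We get a radius $k\in[20r,30r\xi^\eps]$ with the following property. With probability at least $(\Pi(0)-\xi^{-M'})/\log\xi$, the four interfaces from the terminals reach $\partial\Lambda_k$, and their first hitting points are at mutual distances at least $\eta k/3$.

Apply it also to $Q(r)$ with $a=r\xi^{-\eps}/10$, and use Lemmas~\ref{lem:transfer} and~\ref{lem:arms}. We get $k'\in[r\xi^{-\eps}/5,3r/10]$ with the following property. With probability at least $\xi^{-21/8-2\eps}$, the event $Q(k')$ holds and its four interfaces first hit $\partial\Lambda_{k'}$ at mutual distances at least $\eta k'/3$.

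The second event depends only on $\Lambda_{k'}$, and the first only on the complement of $\Lambda_{2k'}$. By Lemma~\ref{lem:ratio}, both occur with probability at least $c$ times the product of their probabilities. Assume that they do, and condition on the eight stopped curves. This reveals the colours of the endpoints of the edges that they cross, and nothing else. It remains to show that $f_0$ is pivotal with conditional probability at least $c(\eta)\xi^{-C\eps}$.

\smallskip
2. \emph{Four regions.} The outer curves cut the exterior of $\Lambda_k$ into four regions $U_1,\dots,U_4$. Each contains one terminal and one arc of $\partial\Lambda_k$. All revealed vertices of $U_i$ have the colour $\tau_i$ of its terminal, and are joined to it by paths of that colour. In the same way, the inner curves cut $\Lambda_{k'}$, minus the interior of the face of $f_0$, into four regions $U'_i$. Each contains one corner of the face, to which its revealed vertices are joined. We number both families cyclically, so that the corner in $U'_i$ has colour $\tau_i$.

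Choose four disjoint corridors $K_i$ lying strictly between $\partial\Lambda_{k'}$ and $\partial\Lambda_k$, such that $K_i$ joins the arc of $U'_i$ to the arc of $U_i$ and is adjacent to no other arc. We give them width and length of order $\eta k'$ and $k'$ in $\Lambda_{k',2k'}$, and of order $\eta k$ and $k$ in $\Lambda_{k/2,k}$. In between, they are angular sectors of fixed opening. Define the sets of vertices
\[
\widehat W_i=\Lambda_{k'}\cup K_i\cup\Lambda_{k,2k},\qquad
W_i=\{\text{unrevealed vertices of }U'_i\cup K_i\cup(U_i\cap\Lambda_{2k})\}.
\]
The sets $W_i\subset\widehat W_i$ are disjoint. An edge that crosses one of the eight curves has both endpoints revealed. Hence every vertex of $\widehat W_i\setminus W_i$ adjacent to $W_i$ is a revealed vertex of $U_i$ or $U'_i$, and so has colour $\tau_i$.

\smallskip
3. \emph{Gluing.} Condition on all spins outside $W_i$, and complete the configuration in $W_i$ by the colour $\tau_i$ on $\widehat W_i\setminus W_i$. By the last observation and monotonicity, the completed configuration dominates, in the direction of $\tau_i$, the model in $\widehat W_i$ with boundary condition $-\tau_i$.

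In the latter model, consider the event that some vertex of $K_i$ is joined by $\tau_i$ paths
\begin{itemize}
\item to a $\tau_i$ circuit around $\Lambda_{k,2k}$, without entering $\Lambda_{k'}$, and
\item to a $\tau_i$ circuit around $\Lambda_{k'/2,k'}$, without entering $\Lambda_{k,2k}$.
\end{itemize}
This event is implied by at most $C(\eta)+C\log(k/k')$ overlapping circuits of the kind in \eqref{eq:circuit}, each with its box $\Lambda_{4n}(y)$ contained in $\widehat W_i$. Since $k/k'\le C\xi^{2\eps}$, FKG bounds its probability below by $c(\eta)\xi^{-C\eps}$.

Suppose that it occurs in the completed configuration. The two large circuits cross the stopped curves, so neither is contained in $W_i$. Follow each of the two paths, and then its circuit, until it first leaves $W_i$. This gives a path of colour $\tau_i$ in the true configuration, from a revealed vertex of $U'_i$ to a revealed vertex of $U_i$.

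We do this successively for $i=1,\dots,4$. With conditional probability at least $c(\eta)\xi^{-C\eps}$, the four corners of the face are then joined to the four terminals by paths of their own colours. In that case $f_0$ is pivotal.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop:main}}
Let $S_j$ be the set of sites within distance $j\ell$ of $S$. For $j\le3$, the two lemmas apply at every site of $S_j$. The sums below have polynomially many terms, so summation preserves $\lesssim$. By Lemma~\ref{lem:face} with \eqref{eq:a}, then Lemma~\ref{lem:poincare}, then \eqref{eq:c},
\[
\xi^{21/8}\sum_{x\in S}\pi(x)\lesssim\sum_{x\in S}V(\Lambda_\ell(x))\lesssim\sum_{x\in S_2}V(\Lambda_r(x))\lesssim\xi^{1/8}\sum_{x\in R}\kappa(x).
\]
By \eqref{eq:b} summed over $x\in S_1$, then Lemma~\ref{lem:poincare}, then \eqref{eq:a} with Lemma~\ref{lem:face},
\[
\xi^{1/8}\sum_{x\in S}\kappa(x)\lesssim\sum_{x\in S_1}V(\Lambda_\ell(x))\lesssim\sum_{x\in S_3}V(\Lambda_r(x))\lesssim\xi^{21/8}\sum_{x\in R}\pi(x).
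\]
Since $\frac{21}8-\frac18=\frac52$ and $\eps$ is arbitrary, the proposition follows.\hfill$\square$

\section{Percolation near the critical point}\label{sec:perco}

Write $\P_h$ for the law with constant field $h$ and $s\equiv0$. Let $H^\pm_h(n)$ be the probability that a $\pm$ path crosses $[-3n,3n]\times[-n,n]$ the long way. The probability of a $\pm$ crossing the short way is $E_h^\pm(n)=1-H_h^\mp(n)$.

K\"ohler-Schindler and Tassion \cite[Theorem 1]{KST} proved that there is an increasing homeomorphism $\Psi$ of $[0,1]$ such that $H\ge\Psi(E)$ for the crossing probabilities of every positively associated bond percolation invariant under the symmetries of $\Z^2$. We apply this to the edges with two plus endpoints. We get $H^+_h\ge\Psi(E^+_h)$, which also reads $H^-_h\ge1-\Psi^{-1}(1-E^-_h)$. So for both colours
\begin{equation}\label{eq:rsw}
E^\pm_h(n)\ge\delta\quad\Longrightarrow\quad H_h^\pm(n)\ge c(\delta)>0 .
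\end{equation}
Put $n_0=\xi^{5/4}$.

\subsection{Comparison with the self-dual model}

\begin{lemma}\label{lem:interp}
Let $\eps\in(0,\frac1{10})$ and $M>0$, and put $a=\xi^{-5/2+\eps}$ and $b=\frac12\xi^{-5/2-\eps}$. For $\xi$ large and $n_0\le n\le\xi^M$,
\[
E^+_a(n)\ge\tfrac14\quad\text{and}\quad E^-_b(n)\ge\tfrac14 .
\]
If also $n\le\xi^{13/8-2\eps}$, then $E^+_0(n)\ge\frac14$.
\end{lemma}

\begin{proof}
Let $R=[-2n,2n]\times[-3n,3n]$ and $R'=[-n,n]\times[-3n,3n]$. A left-right crossing of $\Lambda_{2n}$ is one of $R$, and a left-right crossing of $R$ contains one of $R'$. When $h=0$ and $s=\frac12$, each colour crosses $\Lambda_{2n}$ from left to right with probability exactly $\frac12$, by symmetry and duality. Partition $\Z^2$ into
\[
X=\{|x_1|>\tfrac32n\},\qquad S=\{|x_1|\le\tfrac32n,\ |x_2|\le\tfrac52n\},\qquad Y=\Z^2\setminus(X\cup S).
\]
The square $\Lambda_{2n}$ is at distance at least $n/2$ from $Y$, and $R'$ is at distance at least $n/2$ from $X$. We use three interpolations, indexed by $t\in[0,1]$.

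1. Let $A$ be the left-right plus crossing of $R$. Take $h=ta$ on $R$ and $h=0$ elsewhere. Take $s=\frac12$ on $X$, $s=\frac{1-t}2$ on $S$ and $s=0$ on $Y$. At $t=0$ we have $\P(A)\ge\frac12$. By \eqref{eq:main1},
\[
\frac{d}{dt}\P(A)=a\sum_{x\in R}\kappa(x)-\frac12\sum_{x\in S}\pi(x)\ge-\xi^{-1}.
\]
At $t=1$ we have $s=0$ on $R'$ and $h\le a$ everywhere. Hence $E_a^+(n)\ge\frac12-\xi^{-1}$.

2. Keep the same $A$ and $s$, but take $h=0$. By Cauchy--Schwarz, $\sum_{x\in R}\kappa(x)\le Cn\sqrt\chi\le n\,\xi^{7/8+o(1)}$. By \eqref{eq:main1}, $\P(A)$ decreases by at most $n\,\xi^{-13/8+\eps+o(1)}+\xi^{-1}$ along the interpolation. This gives the bound on $E_0^+(n)$.

3. Let $A$ be the top-bottom plus crossing of $R$, so that $A^c$ is the left-right minus crossing. Take $s=\frac{1-t}2$ everywhere. Take $h=0$ on $X$, $h=tb$ on $S$ and $h=b$ on $Y$. At $t=0$, Lemma~\ref{lem:mix} gives $\P(A^c)\ge\frac12-o(1)$. By \eqref{eq:main2},
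\[
\frac d{dt}\P(A)=b\sum_{x\in S}\kappa(x)-\frac12\sum_{x\in R}\pi(x)\le\xi^{-1}.
\]
At $t=1$, the law in $R'$ differs negligibly from $\P_b$, again by Lemma~\ref{lem:mix}. Hence $E^-_b(n)\ge\frac12-o(1)$.
\end{proof}

\subsection{From polynomial scales to infinite volume}

\begin{lemma}\label{lem:fsc}
There is $\delta_0\in(0,\frac14)$ such that the following holds for $\xi$ large. If $H_h^\tau(n)>1-\delta_0$ for some $n\ge n_0$, then the colour $\tau$ percolates under $\P_h$, and a path of colour $-\tau$ joins $0$ to $\partial\Lambda_m$ with probability at most $Ce^{-cm/n}$.
\end{lemma}

\begin{proof}
Call an edge of $2n\Z^2$ good if the $6n\times2n$ rectangle centred on it and parallel to it has a long-way $\tau$ crossing. By Lemma~\ref{lem:mix}, an edge is bad with probability at most $2\delta_0$, whatever the spins at distance more than $n$ from its rectangle. So any $j$ given edges are all bad with probability at most $(2\delta_0)^{cj}$.

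Call a square of $2n\Z^2$ good if its four edges are good. Their crossings then contain a $\tau$ circuit around the centre of the square. The crossings attached to adjacent good squares are connected, because the squares share an edge. For $\delta_0$ small, a Peierls argument gives an infinite path of good squares. It also gives, with probability at least $1-Ce^{-cm/n}$, a circuit of good squares in $\Lambda_{m/3,2m/3}$, and hence a $\tau$ circuit separating $0$ from $\partial\Lambda_m$.
\end{proof}

\begin{lemma}\label{lem:sharp}
There is an absolute $M_0$ such that the following holds for $\xi$ large, with $N=\xi^{M_0}$. If $h'-h\ge\xi^{-3}$, then for some $n\in[n_0,N]$ we have $H^+_{h'}(n)>1-\delta_0$ or $H^-_h(n)>1-\delta_0$.
\end{lemma}

\begin{proof}
Suppose not. By monotonicity, $E_g^\pm(n)\ge\delta_0$ for all $g\in[h,h']$ and $n\in[n_0,N]$. So $H^\pm_g(n)\ge c$ by \eqref{eq:rsw}. By FKG and Lemma~\ref{lem:mix}, the annulus $\Lambda_{n,3n}$ contains a minus circuit with probability at least $c$, whatever the spins in $\Lambda_{n/2}$. Hence a plus path joins $0$ to $\partial\Lambda_m$ with probability at most $C(n_0/m)^c$, for all $m\le6N$.

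Let $A$ be the event defining $H^+_g(N)$. Then $\Var(\1_A)\ge c$. The OSSS inequality for monotonic measures \cite[Theorem 1.1]{DRT} states that
\[
\Var(\1_A)\le\sum_x\delta_x\Cov(\sigma_x,\1_A),
\]
where $\delta_x$ is the probability that $x$ is revealed by an algorithm that determines $A$. Choose a column of the rectangle uniformly at random, and explore the plus clusters that meet it. The one-arm bound gives $\delta_x\le C(n_0/N)^c$ on average over the column. So the increasing function $g\mapsto\P_g(A)$ has lower right derivative at least $c(N/n_0)^c$ on $[h,h')$. This is impossible if $M_0$ is large.
\end{proof}

Apply Lemma~\ref{lem:sharp} to the pairs $(a,2a)$ and $(b/2,b)$. In each case Lemma~\ref{lem:interp} excludes one of the two alternatives. So there are $n,n'\in[n_0,N]$ with
\begin{equation}\label{eq:end}
H^+_{2a}(n)>1-\delta_0,\qquad H^-_0(n')\ge H^-_{b/2}(n')>1-\delta_0 .
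\end{equation}

\subsection*{Proof of Theorem~\ref{th:euler}}
By \cite[Theorem 1.1]{GMM}, the open edges are the dual edges that separate opposite Ising spins at zero field. An open cluster is finite if and only if it is surrounded by a strong monochromatic circuit. Also $|\beta-\beta_c|\asymp|p-p_c|$. In the first three steps $p>p_c$.

\smallskip
1. \emph{Upper bound on $L$ and lower bound on $\theta$.} By \eqref{eq:end}, Lemma~\ref{lem:fsc} and spin-flip symmetry, a strong monochromatic path joins $0$ to $\partial\Lambda_m$ with probability at most $Ce^{-cm/N}$. So a given point is surrounded by such a circuit of diameter at least $m$ with probability at most $C\sum_{j\ge m}j^2e^{-cj/N}$. This gives $L(p)\le CN$. It also shows that $\Lambda_{N^2}$ meets an infinite open cluster with probability at least $\frac12$. Hence $\theta(p)\ge cN^{-4}$.

\smallskip
2. \emph{Lower bound on $L$.} Say that a scale $n$ is \emph{balanced} if every $6n\times2n$ rectangle has a strong long-way crossing of either prescribed colour with probability at least $c$, whatever the spins at distance more than $n/2$ from it. By Lemma~\ref{lem:interp}, \eqref{eq:rsw}, Lemma~\ref{lem:mix} and spin-flip symmetry, every $n\in[n_0,\xi^{13/8-2\eps}]$ is balanced, with a constant $c$ that does not depend on $\eps$.

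If $n$ is balanced, then $L(p)\ge cn$. Indeed, let $m\ge n$. By FKG, a strong minus path crosses $[0,m]\times[-n,n]$ horizontally with probability at least $e^{-Cm/n}$. Given the spins in this rectangle, a strong plus circuit surrounds it at distance between $n$ and $Cn$ with probability at least $e^{-Cm/n}$, again by FKG. When both occur, the outer boundary of the strong minus cluster of the path lies in a finite open cluster of diameter at least $m$, contained in $\Lambda_{Cm}$. By translation invariance,
\[
Cm^2\,\mu_p(m\le\diam\mathcal C_0<\infty)\ge e^{-Cm/n}.
\]
Letting $m\to\infty$ proves the claim.

\smallskip
3. \emph{Upper bound on $\theta$.} At a balanced scale $n$, the annulus $\Lambda_{n,3n}$ contains a strong plus circuit with probability at least $c$, whatever the spins in $\Lambda_{n/3}$. So for $n_0\le m\le\xi^{13/8-2\eps}$,
\begin{equation}\label{eq:avoid}
\P_0\big(\Lambda_m\text{ meets an infinite open cluster}\mid\sigma_{\Lambda_m}\big)\le C\big(m/\xi^{13/8-2\eps}\big)^{c}.
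\end{equation}
Since $\eps$ is arbitrary, this proves the last assertion of the theorem.

Orient each open edge so that the plus spin is on its left. At every vertex the in-degree equals the out-degree. So if $f_0$ is in an infinite open cluster, an infinite self-avoiding oriented path starts from it. This path turns at every vertex of degree four, and is therefore followed by an interface for a suitable colouring of the faces. Thus $I_2(2,\xi^{1-\eps})$ occurs. By Lemmas~\ref{lem:transfer} and~\ref{lem:arms}, and by \eqref{eq:avoid} with $m=n_0$,
\[
\theta(p)\le\xi^{-5/8+C\eps}\,\xi^{-c}.
\]
The constants do not depend on $\eps$, so it suffices to take $\eps$ small.

\smallskip
4. \emph{The case $p<p_c$.} By \cite[Section 4]{GMM}, $\mu_p$ is dominated by the free FK-Ising measure with edge parameter $2p$, and $2p_c$ is the critical value of that parameter. So (K2) gives $L(p)\le C/(p_c-p)$.

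For the converse, Duminil-Copin, Garban and Pete \cite{DGP} proved that the crossing bounds of (K1) hold, for all boundary conditions, up to the scale $n=c/(\beta-\beta_c)$. This scale is balanced. Indeed, the worst boundary condition for a given colour is the opposite colour, which corresponds to the wired FK measure. With probability at least $c$, the rectangle has an open crossing that is separated from the boundary by a dual circuit, and this crossing receives a fair sign. Step 2 now gives $L(p)\ge c/(p_c-p)$.\hfill$\square$

\subsection*{Proof of Theorem~\ref{th:field}}
By \eqref{eq:end} and Lemma~\ref{lem:fsc}, the plus spins percolate in the field $2a$ and do not percolate in the field $b/2$. So for every small $\eps$ and all large $\xi$,
\[
\tfrac14\xi^{-5/2-\eps}\le h_c(\beta)\le2\xi^{-5/2+\eps}.
\]
Let $m(h)=\E_h\sigma_0$. The GHS inequality gives $m(h)\le h\chi\le h\,\xi^{7/4+o(1)}$. For a lower bound, let $\Sigma$ be the sum of the Ising spins in $\Lambda_r$, with $r=\xi^{1-\eps}$. By (K2), Newman's inequality and the Paley--Zygmund inequality, each of the two events $\{\pm\Sigma\ge cr^{15/8}\}$ has $\P_c$-probability at least $c$. By Lemma~\ref{lem:transfer}, the same holds under $\P_h$ for admissible $h$. Therefore
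\[
m'(h)=\sum_x\Cov(\sigma_0,\sigma_x)\ge cr^{-2}\Var(\Sigma)\ge cr^{7/4}.
\]
It follows that $m(h_c)=h_c\,\xi^{7/4+o(1)}=\xi^{-3/4+o(1)}$.\hfill$\square$

\section{Failure of monotonicity on the square lattice}\label{sec:mono}

The Eulerian configuration now lives on the edges of $\Z^2$ again. Increasing $p$ helps a ring of length $n$ to be open, at a rate of order $n$. An open ring, however, lowers the density of open edges around it, and at $p_c$ this effect is not summable in the distance to the ring.

\subsection*{Proof of Theorem~\ref{th:mono}}
Colour the faces of $\Z^2$ like a chessboard. Each edge borders exactly one black face, so every union of boundaries of black faces is an even subgraph. Let $D_n$ be the subgraph of $\Z^2$ induced by the Euclidean disc of radius $n$. Let $F$ be the union of the boundaries of the black faces that contain an edge from $D_n$ to its complement. Then $F$ is even and $|F|\le Cn$.

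Let $G\supset D_n\cup F$ be a box, and let $\mu_{p,G}$ be Eulerian percolation on $G$. Write $p/(1-p)=\tanh K$, so that $p=p_c$ corresponds to $K=\beta_c$. Let $Z_G$ and $\langle\cdot\rangle_G$ refer to the free Ising model on $G$ at inverse temperature $K$, and put $\sigma_e=\sigma_x\sigma_y$ for $e=xy$. A set $\omega\supset F$ is even if and only if $\omega\setminus F$ is even. The high-temperature expansion therefore gives
\[
\mu_{p,G}(F\text{ is open})=(\sinh K)^{|F|}\,\frac{Z_{G\setminus F}}{Z_G}.
\]
Removing $F$ disconnects $D_n$ from the rest of $G$. Differentiating and using Griffiths' inequalities, we get
\begin{equation}\label{eq:der}
\frac{d}{dK}\log\mu_{p,G}(F\text{ is open})\le|F|\coth K-\sum_{e\subset D_n}\big(\langle\sigma_e\rangle_G-\langle\sigma_e\rangle_{D_n}\big),
\end{equation}
and every term of the sum is nonnegative.

Take $K=\beta_c$. Hongler and Smirnov \cite{HS} proved that, if $z$ is in the open unit disc and $e$ is the horizontal edge nearest to $nz$, then
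\[
n\big(\langle\sigma_e\rangle_{\Z^2}-\langle\sigma_e\rangle_{D_n}\big)\longrightarrow\frac{c}{1-\|z\|_2^2}.
\]
The limit is not integrable on the disc. By Fatou's lemma,
\[
\frac1n\sum_{e\subset D_n}\big(\langle\sigma_e\rangle_{\Z^2}-\langle\sigma_e\rangle_{D_n}\big)\longrightarrow\infty .
\]
We may thus fix $n$, and then a box $G_0$, so that the right side of \eqref{eq:der} is at most $-2$ for $G=G_0$ and $K=\beta_c$. By continuity it is at most $-1$ on an interval around $\beta_c$. By Griffiths' inequality, it is at most $-1$ on the same interval for every $G\supset G_0$.

As $G\uparrow\Z^2$, $\mu_{p,G}$ converges to $\mu_p$, by the uniqueness proved in \cite{GMM}. So for $K<K'$ in this interval, with corresponding parameters $p<p'$,
\[
\mu_{p'}(F\text{ is open})\le e^{-(K'-K)}\mu_p(F\text{ is open}).
\]
The right side is positive, because $F$ is the contour of a spin configuration and the Ising model has finite energy.\hfill$\square$

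\end{document}
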